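\documentclass[reqno,12pt,oneside]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[margin=2.8cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newcommand{\mb}{\mathbb}
\newcommand{\mc}{\mathcal}
\newcommand{\ov}{\overline}
\newcommand{\eps}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\ev}{\operatorname{ev}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\title[Virasoro constraints in FJRW theory]{A Residue Formula and the Virasoro Constraints for FJRW Correlation Functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the Virasoro conjecture for the algebraic FJRW theory of every nondegenerate quasihomogeneous polynomial with every admissible group. The result holds in all genera and for all insertions, narrow or broad. No semisimplicity is assumed.
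\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Witten's gauged linear $\sigma$-model (GLSM) \cite{W93} joins two enumerative theories attached to a polynomial: the Gromov--Witten theory of its zero locus and its Landau--Ginzburg A-model. Fan--Jarvis--Ruan \cite{FJR} built the latter from the Witten equation, and it is now called FJRW theory. Polishchuk--Vaintrob \cite{PV} gave an algebraic construction, which was extended to other phases of the GLSM in \cite{CFGKS,FK}.

The broad states, which come from the vanishing cohomology of the superpotential, are the least understood part of these theories. Even the invariance of their correlation functions is a substantial matter, as the wall-crossing formula of Tian--Xu \cite{TX} shows. Once the correlation functions are defined, one wants the equations that govern them. The basic prediction is the Virasoro conjecture. It is due to Eguchi--Hori--Xiong and Katz in Gromov--Witten theory \cite{EHX,Get}, and He--Shen \cite{HS} formulated it for FJRW theory.

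For a point the conjecture is the Witten--Kontsevich theorem \cite{W91,Kon}. In genus zero it follows from the general structure of the theory \cite{LT}. For semisimple theories it follows from the work of Givental and Teleman \cite{Giv,Tel}. He--Shen verified it for invertible polynomials with maximal group, for certain polynomials in two variables, and for certain Calabi--Yau pairs. In Gromov--Witten theory there are results without semisimplicity for curves \cite{OP} and toric bundles \cite{CGT}, and recently for complete intersections in projective space \cite{GZZ,OAI}. These arguments draw on the geometry of the target, such as its degenerations and torus actions on related spaces. A general Landau--Ginzburg pair is not semisimple and offers no evident substitute for this geometry. As far as we know, its Virasoro constraints have remained open.

\subsection{Main result}

Let $W$ be a quasihomogeneous polynomial of weight one on $V={\mb C}^N$ with an isolated critical point. Let $q_j$ be the weights of the variables and put $\hat c=\sum_j(1-2q_j)$. Let $G$ be a finite group of diagonal symmetries of $W$ containing $J=(e^{2\pi iq_j})_j$. We call $(W,G)$ an {\bf admissible pair}.

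For $\gamma=(e^{2\pi i\theta_j})_j\in G$, with $0\le\theta_j<1$, let $W_\gamma$ be the restriction of $W$ to the fixed subspace $V^\gamma$. The state space is
\[
{\mc H}=\bigoplus_{\gamma\in G}{\mc H}_\gamma,\qquad {\mc H}_\gamma=\big({\rm Jac}(W_\gamma)\,dx\big)^G .
\]
It has a pairing $\eta$ and a unit ${\bf 1}\in{\mc H}_J$. The parity of ${\mc H}_\gamma$ is that of $\dim V^\gamma$, and $\gamma$ is {\bf broad} if $V^\gamma\ne0$. If $\phi\in{\mb C}[V^\gamma]$ has weight $|\phi|$, its {\bf Hodge degree} is
\begin{equation}\label{eq:p}
p(\phi)=\sum_{\theta_j\neq0}(\theta_j-q_j)+\sum_{\theta_j=0}(1-2q_j)-|\phi| .
\end{equation}
Set $\mu=p-\hat c/2$. Vanishing cohomology has two Hodge gradings, exchanged by complex conjugation. We use the one that corresponds to the holomorphic degree, as in Katz's formulation.

Choose a homogeneous basis $\phi_a$ with $\phi_0={\bf 1}$. The total potential is
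\[
{\mc A}=\exp\sum_{2g-2+n>0}\frac{\hbar^{g-1}}{n!}\Big\langle\Big(\sum_{a,j}t^a_j\tau_j(\phi_a)\Big)^n\Big\rangle_g .
\]
Write $(x)_k=x(x+1)\cdots(x+k-1)$, $\tilde t^a_j=t^a_j-\delta^a_0\delta_{j1}$ and $\partial_{a,j}=\partial/\partial t^a_j$, with $\partial_{a,-1}=0$. With the usual signs for odd variables, define
\begin{align*}
L_k={}&\sum_{a,j}(\mu_a+j+\tfrac12)_{k+1}\,\tilde t^a_j\,\partial_{a,j+k}
+\frac\hbar2\sum_{a,b}\sum_{i+j=k-1}(-1)^{i+1}(\mu_b-i-\tfrac12)_{k+1}\,\eta^{ab}\partial_{a,i}\partial_{b,j}\\
&+\frac{\delta_{k,-1}}{2\hbar}\sum_{a,b}\eta_{ab}t^a_0t^b_0+\frac{\delta_{k,0}}4\,{\rm str}\big(\tfrac14-\mu^2\big).
\end{align*}

\begin{thm}\label{thm:main}
Let $(W,G)$ be any admissible pair, and let ${\mc A}$ be the total potential of its algebraic FJRW theory. Then $L_k{\mc A}=0$ for every $k\ge-1$.
\end{thm}

The algebraic theory is recalled in Section \ref{sec:setting}. By Chang--Li--Li \cite{CLL} it agrees with the analytic theory on narrow states. So the theorem also holds for the analytic theory whenever ${\mc H}$ has no broad states. We do not compare the two constructions on broad states, and we do not treat the other phases of the GLSM.

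The proof is a residue computation on the universal curve. At a moving point $w$ we modify the line bundles of the theory, and also the tangent bundle of the curve, by powers of the function $e^{\eps/\zeta}$. Here $\zeta$ is a coordinate at $w$ and $\eps^4=0$. Quasihomogeneity of $W$ allows the virtual class to deform along with these modifications, provided that it is regarded as a class in Hodge cohomology. There is a third order differential operator in $\eps$ which does not depend on the coordinate. We apply it to the deformed class and localize to the places where $w$ meets a marking or a node. The outcome is the equation $L_2{\mc A}=0$. No known case of the conjecture is used, so for $N=0$ the argument also proves the Witten--Kontsevich theorem.

Several ingredients are classical. The relative determinants and their behavior under coordinate changes come from \cite{BS,ADKP}. The localization is a version of the residue formula of Bott and Carrell--Lieberman \cite{Bott,CL}. Our expression for the virtual class is an algebraic form of the Mathai--Quillen formula \cite{MQ}, and its derived setting follows Polishchuk \cite{Pol}. The vector field $\xi$ below plays the role of the commuting ghost in the Verlindes' treatment of topological gravity \cite{VV}.

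The plan is the following. Section \ref{sec:abstract} sets up virtual classes in Hodge cohomology in an abstract form. Section \ref{sec:setting} recalls FJRW theory and reduces Theorem \ref{thm:main} to one identity. Section \ref{sec:twist} constructs the deformed classes. Section \ref{sec:local} contains the computations at the moving point, and Section \ref{sec:res} assembles them.

\section{Virtual Classes in Hodge Cohomology}\label{sec:abstract}

The construction in this section resembles cosection localization. The difference is that the complex carrying the cosection need not be a tangent complex.

\subsection{Traces}

We work with Deligne--Mumford stacks over ${\mb C}$, possibly derived. Zero loci are derived zero loci. Determinant lines are graded, and signs follow the Koszul rule.

Let $f:Z\to B$ be proper and quasi-smooth, and suppose that the determinant of its relative tangent complex is pulled back from a line bundle ${\mc D}$. Grothendieck duality gives a trace
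\[
\tr_{Z/B}:H^\bullet(Z,f^*{\mc F})\to H^\bullet(B,{\mc F}\otimes{\mc D}),
\]
compatible with composition and base change. If $Z$ is the zero locus of a section of a vector bundle $K^\vee$, then ${\mc O}_Z$ is the Koszul complex $\Lambda^\bullet K$, and the trace is the projection to the top exterior power.

\subsection{Hodge data}

Let $B$ be a classical stack on which every coherent sheaf is a quotient of a vector bundle.

\begin{defn}\label{def:datum}
A {\bf Hodge datum} $(U,U',{\mc E},{\mb T},\alpha)$ over $B$ consists of the following.
\begin{enumerate}
\item Perfect complexes $U,U'$ of amplitude $[0,1]$ and a vector bundle ${\mc E}$ on $B$.
\item An exact triangle $U'\to{\mb T}\to{\mc E}^\vee$ on the total space ${\mc M}={\rm Spec}\,\Sym U^\vee$.
\item A morphism $\alpha:{\mb T}\to{\mc O}_{\mc M}[-1]$ which is nonzero on $H^1$ at every closed point outside the zero section.
\end{enumerate}
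\end{defn}

Choose a vector bundle $K$ on $B$ and a map $K[-1]\to U'$ which is surjective on $H^1$. Let $A'$ and $F$ be the cones of $K[-1]\to U'$ and $K[-1]\to{\mb T}$. They are vector bundles, and
\[
0\to{\mc E}\to F^\vee\to A'^\vee\to0
\]
is exact. This gives a contraction $\int_{A'}:\Lambda^\bullet F^\vee\to\Lambda^\bullet{\mc E}\otimes\det A'^\vee$.

The restriction of $\alpha$ to $K[-1]$ is a section of $K^\vee$. Its zero locus $Z\subset{\mc M}$ is finite over $B$, by Item (3). On $Z$ the morphism $\alpha$ factors canonically through $F$, and defines a class $\vartheta\in H^{-1}(Z,F^\vee)$. For a function $\phi$ on ${\mc M}$ we set
\begin{equation}\label{eq:c}
c(\phi)=\tr_{Z/B}\Big(\phi\int_{A'}\exp\vartheta\Big)\ \in\ H^\bullet\big(B,\Lambda^\bullet{\mc E}\otimes\det U\otimes(\det U')^{-1}\big).
\end{equation}

\begin{lemma}\label{lem:ext}
Let $0\to F\to F_1\to Q\to0$ be an exact sequence of vector bundles on a derived stack $Z$, and let $\vartheta:F\to{\mc O}[-1]$ be a morphism. Let $Z_1$ be the zero locus of the obstruction $Q\to F[1]\to{\mc O}$ to extending $\vartheta$, and let $\vartheta_1$ be the tautological extension on $Z_1$. Then $\tr_{Z_1/Z}\exp\vartheta_1$ is the image of $\exp\vartheta$ under the natural inclusion $\Lambda^\bullet F^\vee\to\Lambda^\bullet F_1^\vee\otimes\det Q$.
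\end{lemma}

\begin{proof}
The map $Z_1\to Z$ is the pullback along $\vartheta$ of the map of total spaces $F_1^\vee[-1]\to F^\vee[-1]$, so it suffices to treat the latter. The two algebras of functions are $\Lambda^\bullet F_1$ and $\Lambda^\bullet F$, with zero differential. If $Q$ has rank $r$, the trace is the contraction $\Lambda^{j+r}F_1\to\Lambda^jF\otimes\det Q$. The homogeneous terms of $\exp\vartheta_1$ and $\exp\vartheta$ are the identity tensors of $\Lambda^{j+r}F_1$ and $\Lambda^jF$. The inclusion in the statement is the transpose of the contraction, and the claim follows.
\end{proof}

\begin{cor}\label{cor:natural}
The class \eqref{eq:c} is independent of $K$. It commutes with base change and with pushing out the datum along a map of vector bundles ${\mc E}\to{\mc E}_0$.
\end{cor}

\begin{proof}
Two choices $K,Q$ are both compared with $K\oplus Q$ by Lemma \ref{lem:ext}. The other assertions are clear from \eqref{eq:c}.
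\end{proof}

\subsection{Gluing}

Start with a Hodge datum $(\tilde U,\tilde U',{\mc E},\tilde{\mb T},\tilde\alpha)$, with total space $\tilde{\mc M}$ and class $\tilde c$. Let $Q$ be a vector space, let $d:\tilde U\to Q\otimes{\mc O}_B$ be a map, and let $U$ be its fiber. Suppose we have compatible triangles
\[
\tilde U'\to U'\to Q\otimes{\mc O}_B,\qquad \tilde{\mb T}\to{\mb T}\to Q\otimes{\mc O}_{\tilde{\mc M}} .
\]
Suppose that the obstruction to extending $\tilde\alpha$ to ${\mb T}$ is written as $M\cdot d$, for a square matrix $M$ of functions on $\tilde{\mc M}$. On ${\mc M}=\{d=0\}$ this expression trivializes the obstruction, and so determines an extension $\alpha$.

\begin{lemma}\label{lem:glue}
The class of $(U,U',{\mc E},{\mb T},\alpha)$ satisfies $c(\phi)=\tilde c(\phi\det M)$ for every function $\phi$ on $\tilde{\mc M}$.
\end{lemma}

\begin{proof}
A bundle $K$ chosen for $\tilde U'$ also serves for $U'$. Then $Z$ is the zero locus of $d$ in $\tilde Z$. It maps to the zero locus $Z_1$ of $M\cdot d$, and $\vartheta$ is the pullback of the class $\vartheta_1$ of Lemma \ref{lem:ext}. On the top terms of the Koszul complexes this pullback is multiplication by $\det M$. Hence $\tr_{Z/\tilde Z}\exp\vartheta=\det M\cdot\tr_{Z_1/\tilde Z}\exp\vartheta_1$. Now apply Lemma \ref{lem:ext}.
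\end{proof}

\section{The Virasoro Constraints}\label{sec:setting}

We recall the algebraic FJRW theory and state the identity that will occupy the rest of the paper.

\subsection{Spin curves and their virtual classes}

Fix $g$ and $\gamma_1,\dots,\gamma_n\in G$ with $2g-2+n>0$. Let $S$ be the stack of rigidified spin curves of this type \cite[Section 3]{PV}. It is smooth and proper of dimension $m=3g-3+n$, it has the resolution property, and its deformation theory is that of twisted curves.

Let $\pi:C\to S$ be the universal twisted curve, with markings $x_i$ and marking divisor $D$. Write $\omega$ for the dualizing sheaf, $\omega_{\log}=\omega(D)$ and $T=\omega_{\log}^{-1}$. The curve carries line bundles $L_j$, which are roots $\omega_{\log}^{q_j}$. If $\gamma_i=(e^{2\pi i\theta_j})_j$ and $x$ is a coarse coordinate at $x_i$, then the local sections of $L_j$ have the form
\[
x^{\theta_j}f(x)\,(dx/x)^{q_j}
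\]
with $f$ holomorphic. A section $u$ of ${\mc L}=\bigoplus_jL_j$ has values $\ev_i(u)\in V^{\gamma_i}$. It gives a section $W(u)$ of $\omega_{\log}$ whose residues are $W(\ev_i(u))$. Put ${\mc V}=\bigoplus_iV^{\gamma_i}$.

Polishchuk and Vaintrob \cite[Section 4]{PV} choose a resolution $R\pi_*{\mc L}=[A\to E]$ for which $\ev$ is a surjection from $A$ to ${\mc V}$. On the total space $Y$ of $A$ the differential is a section $s$ of $E$. They construct a section ${\sf a}$ of $E^\vee$ with
\[
\langle{\sf a},s\rangle=\sum_iW\circ\ev_i .
\]
It represents the null-homotopy of this function on $\{s=0\}$ given by the residue theorem; see also \cite{Pol}. The Koszul matrix factorization $\{{\sf a},s\}$ is supported on the zero section. For $\phi=\phi_1\otimes\dots\otimes\phi_n$ the virtual class is
\begin{equation}\label{eq:PV}
c(\phi)=\int_{Y/S}{\rm td}(E)\,{\rm ch}\{{\sf a},s\}\wedge\ev^*(\phi\,dx)\ \in\ \bigoplus_{p,q}H^q(S,\Omega^p_S),
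\end{equation}
where ${\rm ch}$ is the localized Chern character. This is the Hodge-theoretic form of the construction used in \cite{FK}; for the passage from Hochschild homology see \cite{CFGKS,KP}.

The class $\Omega_{g,n}(\phi)$ is the pushforward of $c(\phi)$ to $\ov{\mc M}_{g,n}$, multiplied by a normalizing constant which depends only on the discrete data. The correlation functions are
\[
\Big\langle\prod_i\tau_{k_i}(\phi_i)\Big\rangle_g=\int_{\ov{\mc M}_{g,n}}\Omega_{g,n}(\phi)\prod_i\psi_i^{k_i}.
\]
The conventions in the literature differ by rescalings of $\hbar$ and of the graded pieces of ${\mc H}$. These do not affect Theorem \ref{thm:main}.

For $u_\pm\in V^\gamma$, choose a quasihomogeneous polynomial matrix $M_\gamma$ with
\begin{equation}\label{eq:Delta}
dW_\gamma(u_+)-dW_\gamma(u_-)=M_\gamma(u_+,u_-)\,(u_+-u_-),
\end{equation}
and put $\Delta_\gamma=\det M_\gamma$. This is the Chern character of the diagonal matrix factorization \cite{PV2}. We use the following results of \cite[Section 5]{PV} and \cite{FK}.

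\begin{fact}\label{fact}
The classes $\Omega_{g,n}$ form a cohomological field theory with unit ${\bf 1}$. In particular the string and dilaton equations hold.

The composition law arises as follows. On a boundary component of $S$ with a node of type $\gamma$, the virtual class is that of the normalized curve with $\Delta_\gamma$ inserted. Summing over these components with their multiplicities and normalizing amounts to averaging $\Delta_\gamma$ over $G$ and multiplying it by a scalar. This turns $\Delta_\gamma$ into the component of $\eta^{-1}$ in ${\mc H}_\gamma\otimes{\mc H}_{\gamma^{-1}}$.
\end{fact}

\subsection{Reduction to one identity}

Throughout the paper we put
\[
P(x)=x^3-x,\qquad a=\frac{5-\hat c}2 .
\]
For a product $\Pi$ of insertions, let $\langle\tau_i(\phi),\tau_j(\phi')\,|\,\Pi\rangle_g$ denote the sum of $\langle\tau_i(\phi)\tau_j(\phi')\Pi\rangle_{g-1}$ and of the products $\langle\tau_i(\phi)\Pi_1\rangle_{g_1}\langle\tau_j(\phi')\Pi_2\rangle_{g_2}$, taken over all ordered stable splittings of $g$ and $\Pi$.

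\begin{thm}\label{thm:L2}
Let $n\ge1$ and $2g-2+n>0$. Let $\Pi=\prod_{i=1}^n\tau_{k_i}(\phi_i)$, where $\phi_i$ is homogeneous of degree $\mu_i$. Let $\Pi^{(i)}$ be obtained from $\Pi$ by raising $k_i$ by two. Then
\begin{equation}\label{eq:L2}
\begin{split}
P(a)\langle\tau_3({\bf 1})\Pi\rangle_g={}&\sum_iP(k_i+\mu_i+\tfrac32)\langle\Pi^{(i)}\rangle_g\\
&-\sum_{b,c}\eta^{bc}P(\mu_c+\tfrac12)\langle\tau_0(\phi_b),\tau_1(\phi_c)\,|\,\Pi\rangle_g .
\end{split}
\end{equation}
\end{thm}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Equation \eqref{eq:L2} says that the part of ${\mc A}^{-1}L_2{\mc A}$ of genus $g$ and degree $n$ in $t$ vanishes. If $(g,n)$ is unstable, every term of that part is zero for dimension reasons. The dilaton operator commutes with $L_2$. So for $g\geq2$ the coefficient of $t^0_1$ is $2g-2$ times the part with $n=0$, and that part vanishes too. Thus $L_2{\mc A}=0$.

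The string equation is $L_{-1}{\mc A}=0$. Since $[L_k,L_l]=(k-l)L_{k+l}$ \cite{Get,HS}, the operators $L_{-1}$ and $L_2$ generate all the others.
\end{proof}

We prove Theorem \ref{thm:L2} in Sections \ref{sec:twist}--\ref{sec:res}. From now on $n\ge1$, and each $\phi_i$ is represented by a quasihomogeneous polynomial.

\section{Deforming the Virtual Class}\label{sec:twist}

We construct a Hodge datum which depends on a point of the curve and on a nilpotent parameter. Then we identify its class when the parameter vanishes, and we compute its restriction to the boundary.

\subsection{The moving point}

Let $S^+$ be the total space of $C$. It is a smooth proper stack of dimension $m+1$. Marking the diagonal point $w$ and stabilizing gives a family of twisted curves $\pi^+:C^+\to S^+$, with a contraction $\rho$ to the pullback of $C$.

The map $\rho$ is an isomorphism except over the marking loci $D_i\subset S^+$ and the locus of nodes $\Sigma\subset S^+$. There it contracts a rational component $R$ containing $w$, which we call the {\bf bubble}. The bubble has two special points besides $w$. Over $D_i$ they are $x_i$ and a node, and over $\Sigma$ both are nodes. The smoothing parameters of these nodes are normal coordinates to $D_i$ and $\Sigma$.

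Let $B$ be the third infinitesimal neighborhood of the zero section in the tangent line at $w$. A formal coordinate $\zeta$ at $w$ identifies ${\mc O}_B$ with ${\mc O}_{S^+}[\eps]/(\eps^4)$. The principal part $\eps/\zeta$ does not depend on $\zeta$. We pull all families back to $B$.

For $s\in{\mb Q}$, let ${\mc N}^s$ be the line bundle on $C^+$ which equals ${\mc O}$ away from $w$ and $e^{s\eps/\zeta}{\mc O}$ near $w$. Since $R\rho_*{\mc O}={\mc O}$, these bundles descend to $C$, compatibly with addition of the exponents. We keep the same notation for them. At a marking or a node of $C^+$ we always use the given trivialization of ${\mc N}^s$.

\subsection{The deformed cotangent bundle}

Put
\[
{\mc E}^{\log}=\pi_*(\omega\otimes\omega_{\log}\otimes{\mc N}^{-1})=\big(R^1\pi_*(T\otimes{\mc N})\big)^\vee .
\]
Let $\iota:\partial\to B$ parametrize curves $C$ with a chosen node. The coefficient of $(dx/x)^2$ at the node defines a surjection ${\mc E}^{\log}\to\iota_*{\mc N}^{-1}$. Its kernel ${\mc E}$ is a vector bundle. At $\eps=0$ these two bundles are the pullbacks of $\Omega_S(\log)$ and $\Omega_S$.

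Allowing a double pole at $x_i$ gives an extension of ${\mc O}$ by ${\mc E}$. We denote its class by
\[
\xi'(x_i)\in H^1(B,{\mc E}).
\]
The notation records that the principal part $(dx/x)^2$ pairs with a vector field $\xi$ vanishing at $x_i$ by taking its derivative. At $\eps=0$ the extension is the Atiyah sequence of the tangent line. We normalize first Chern classes in Hodge cohomology so that $\xi'(x_i)$ then equals $-\psi_i$. Put $\Psi_i=-\xi'(x_i)$.

\subsection{The deformed Hodge datum}

Let ${\mc L}_0=\bigoplus_jL_j\otimes{\mc N}^{-q_j}$. Let ${\mc L}_1$ be the sheaf of sections of $\bigoplus_jL_j\otimes{\mc N}^{1-q_j}$ that vanish at the markings. Set
\[
U=R\pi_*{\mc L}_0,\qquad U'=R\pi_*{\mc L}_1 .
\]
In a logarithmic coordinate, the Lie derivative of a $q$-differential is ${\rm Lie}_\xi u=\xi u'+q\xi'u$. For every invertible function $h$ it satisfies
\[
{\rm Lie}_{h\xi}(h^{-q}u)=h^{1-q}\,{\rm Lie}_\xi u .
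\]
It also vanishes at markings and nodes, because logarithmic derivatives of functions vanish there. So for local sections $\xi$ of $T\otimes{\mc N}$ and $u$ of ${\mc L}_0$, we obtain a section ${\rm Lie}_\xi u$ of ${\mc L}_1$.

By quasihomogeneity, $W(u)$ is a section of $\omega_{\log}\otimes{\mc N}^{-1}$, so $\xi W(u)$ is a function. For the same reason $dW(u)v$ is a section of $\omega$ when $v$ is a section of ${\mc L}_1$. Cartan's formula gives $dW(u)\,{\rm Lie}_\xi u=d(\xi W(u))$. We therefore have a map of complexes in degrees $-1$ and $0$,
\begin{equation}\label{eq:chain}
\big[T\otimes{\mc N}\xrightarrow{\ \xi\mapsto{\rm Lie}_\xi u\ }{\mc L}_1\big]\longrightarrow\big[{\mc O}\xrightarrow{\ d\ }\omega\big],\qquad
(\xi,v)\mapsto\big(\xi W(u),\,dW(u)v\big).
\end{equation}
These maps are linear over the functions of the base and polynomial in $u$. Hence they make sense for the universal section $u$ over the derived total space ${\mc M}$ of $U$. (The polynomial identities hold strictly if $R\pi_*$ is computed with Thom--Sullivan cochains.)

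Let ${\mb T}^{\log}$ be the direct image of the left side of \eqref{eq:chain}. It fits in a triangle $U'\to{\mb T}^{\log}\to({\mc E}^{\log})^\vee$. Composing \eqref{eq:chain} with the de Rham trace gives a map ${\mb T}^{\log}\to{\mc O}[-1]$.

Next we remove the logarithmic structure. Over $\partial$, let $\nu$ be the normalization at the chosen node. The map \eqref{eq:chain} is still defined when $T\otimes{\mc N}$ and ${\mc O}$ are replaced by $\nu_*\nu^*(T\otimes{\mc N})$ and $\nu_*{\mc O}$. This gives a complex ${\mb T}^\partial$ with a compatible map to ${\mc O}[-1]$, and a triangle
\begin{equation}\label{eq:bdry}
({\mb T}^\partial)^\vee\to\iota^*({\mb T}^{\log})^\vee\to{\mc N}^{-1}.
\end{equation}
Define ${\mb T}^\vee$ as the fiber of $({\mb T}^{\log})^\vee\to\iota_*{\mc N}^{-1}$. It is the fiber product of $({\mb T}^{\log})^\vee$ and $\iota_*({\mb T}^\partial)^\vee$ over $\iota_*\iota^*({\mb T}^{\log})^\vee$. So the two compatible traces define a morphism $\alpha:{\mb T}\to{\mc O}[-1]$. By the definition of ${\mc E}$ there is a triangle $U'\to{\mb T}\to{\mc E}^\vee$.

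On $H^1({\mc L}_1)$, the map $\alpha$ is the Serre pairing with $dW(u)$. If it vanishes at a closed point, then $dW(u)=0$ on the whole curve, and hence $u=0$. We have thus constructed a Hodge datum. Denote its class by $c^\eps(\phi)$, where $\phi$ stands for the function $\prod_i\phi_i(u(x_i))$. It takes values in $\Lambda^\bullet{\mc E}\otimes{\mc D}_W$, where
\[
{\mc D}_W=\det U\otimes(\det U')^{-1}\otimes(\det{\mc V})^{-1}
\]
and $\det{\mc V}$ is trivialized by $dx$. At $\eps=0$ the line ${\mc D}_W$ is canonically trivial.

\begin{prop}\label{prop:zero}
The restriction of $c^\eps(\phi)$ to $\eps=0$ is the pullback of the class \eqref{eq:PV}.
\end{prop}

\begin{proof}
At $\eps=0$ the datum is pulled back from $S$, so we work over $S$. The left side of \eqref{eq:chain} is then the logarithmic deformation complex of $(C,{\mc L},u)$ with fixed values at the markings. Its variant over $\partial$ governs the deformations that preserve the node. Thus \eqref{eq:bdry} is the residue triangle, and ${\mb T}$ is the tangent complex of $\ev:{\mc M}\to{\mc V}$.

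Let ${\mc W}$ be the total space of the vector bundle $\pi_*\omega_{\log}$. Taking residues maps it onto the hyperplane $\sum_ir_i=0$ in ${\mb C}^n$. The tangent complex of ${\mc W}\to{\mb C}^n$ has $H^1=R^1\pi_*\omega={\mc O}$, the normal line of this hyperplane. The morphism $u\mapsto W(u)$ from ${\mc M}$ to ${\mc W}$ has differential $(\xi,v)\mapsto(\xi,dW(u)v)$. By \eqref{eq:chain}, $\alpha$ is this differential followed by the projection to $H^1$. In other words, $\alpha$ is the differential, relative to ${\mc V}$, of the null-homotopy of $\sum_iW\circ\ev_i$ given by the residue theorem.

In the model of Section \ref{sec:setting} this null-homotopy is ${\sf a}\chi$, where $\chi$ denotes the Koszul variables for the equations $s=0$. Take $K=E$. Then $F=T_{Y/{\mc V}}$ and $Z=\{s={\sf a}=0\}$. Let $\bar\chi$ denote the Koszul variables for ${\sf a}=0$. Choose a metric on $E$, with Chern connection $\nabla$ and curvature ${\sf R}$. In the Dolbeault model, the cotangent complex of ${\mc M}\to{\mc V}$ has differential $\nabla s+{\sf R}\chi$, and the differential of ${\sf a}\chi$ has components ${\sf a}$ and $(\nabla{\sf a})\chi$. Therefore, with Koszul signs understood,
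\[
\vartheta=\bar\chi\,\nabla s+(\nabla{\sf a})\chi+\bar\chi\,{\sf R}\chi
\]
modulo forms pulled back from ${\mc V}$. The factor $\ev^*dx$ in \eqref{eq:PV} kills those forms.

The trace in \eqref{eq:c} is computed in three steps. One multiplies by the Gaussian cocycle $\exp(-\delta(\bar s\chi+\bar{\sf a}\bar\chi))$, where $\delta$ is the total differential. One takes the top coefficient in $\chi$ and $\bar\chi$. Finally one integrates over $Y/S$. By the Mathai--Quillen formula \cite{MQ}, the form obtained from $\exp\vartheta$ in the first two steps is ${\rm td}(E)$ times the Chern character form of the superconnection on $\Lambda^\bullet E^\vee$ built from $\nabla$, the differential of $\{{\sf a},s\}$, and its adjoint. This is the integrand of \eqref{eq:PV}.
\end{proof}

\subsection{Restriction to the boundary}

Consider a family of curves in $\partial$ whose node has type $\gamma$ and branches $x_\pm$. Suppose that ${\mc N}^s$ is trivialized at the node, compatibly in $s$. After passing to a finite cover, rigidify the node so that the gluing condition reads $u_+=u_-$, where $u_\pm=u(x_\pm)\in V^\gamma$. The residues of $W(u)$ on the two branches are then $W(u_+)$ and $-W(u_-)$.

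The normalized curve, marked also at $x_\pm$, has its own Hodge datum. Denote its bundle by ${\mc E}_0$ and its class by $\tilde c^{\,\eps}$. Restriction of quadratic differentials gives a map ${\mc E}\to{\mc E}_0$.

\begin{prop}\label{prop:split}
The image of $c^\eps(\phi)$ under this restriction is $\tilde c^{\,\eps}(\phi\otimes\Delta_\gamma)$.
\end{prop}

\begin{proof}
By Corollary \ref{cor:natural} and \eqref{eq:bdry}, the image is the class of the datum in which $\xi$ is a vector field on the normalization. Its space ${\mc M}$ is the zero locus of $u_+-u_-$ in $\tilde{\mc M}$. Its complex ${\mb T}$ differs from $\tilde{\mb T}$ in allowing a common value $v_+=v_-\in V^\gamma$ in place of $v_\pm=0$. Since ${\rm Lie}_\xi u$ vanishes at $x_\pm$, this complex is defined on all of $\tilde{\mc M}$.

On $\tilde{\mc M}$, the obstruction to extending $\tilde\alpha$ is the sum of the two residues of $dW(u)v$. This sum is
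\[
\big(dW_\gamma(u_+)-dW_\gamma(u_-)\big)v_+ .
\]
The dualizing sheaf of the nodal curve is the kernel of the sum of residues. So $\alpha$ is the extension determined by the homotopy $u_+\simeq u_-$, that is, by \eqref{eq:Delta}. Now apply Lemma \ref{lem:glue}.
\end{proof}

\section{Computations at the Moving Point}\label{sec:local}

This section is local at $w$. We find how the determinant lines depend on the coordinate, construct an element which does not depend on it, and evaluate the deformed class when $w$ lies on a bubble.

\subsection{Determinant lines}

Let $H_+={\mc O}_B[[\zeta]]$, $H_-=\zeta^{-1}{\mc O}_B[\zeta^{-1}]$ and $H^s_+=e^{s\eps/\zeta}H_+$. For a line bundle ${\mc F}$ on $C^+$ with a frame at $w$, the line
\begin{equation}\label{eq:reldet}
\det R\pi^+_*({\mc F}\otimes{\mc N}^s)\otimes(\det R\pi^+_*{\mc F})^{-1}
\end{equation}
is the relative determinant of the lattices $H_+^s$ and $H_+$. Projection along a complement $H'$ of $H_+$ identifies the two lattices, and so gives a generator $\tau(H')$ of this line. An automorphism $h$ preserving both lattices acts on the line by a scalar, and $h\cdot\tau(H')=\tau(hH')$.

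\begin{lemma}\label{lem:det}
The operator $\zeta^{k+1}\partial_\zeta+c\zeta^k$ acts on the line \eqref{eq:reldet} by $(c-1)s\eps$ if $k=1$, and by $-s^2\eps^2/2$ if $k=2$. Multiplication by $(1+\zeta)^c$ acts by $e^{cs\eps}$.
\end{lemma}

\begin{proof}
Put $t=s\eps$, and let ${\rm pr}$ be the projection to $H_+$ along $H_-$. The lattice $H_+^s$ is the graph of the map $\Phi:H_+\to H_-$ given by $f+\Phi f=e^{t/\zeta}\,{\rm pr}(e^{-t/\zeta}f)$. For $0\le j<k$, the coefficient of $\zeta^{j-k}$ in $\Phi(\zeta^j)$ is
\[
\Phi_{k,j}=(-1)^j\binom{k-1}{j}\frac{t^k}{k!}.
\]
An infinitesimal automorphism ${\sf D}$ changes $\tau(H_-)$ by the trace of ${\rm pr}\circ{\sf D}\circ\Phi$. For the operator in the statement, this trace is $\sum_j(j-k+c)\Phi_{k,j}$. For multiplication by $\zeta^k$ it is $\sum_j\Phi_{k,j}$, which equals $t$ if $k=1$ and vanishes if $k>1$. Exponentiating gives the last assertion.
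\end{proof}

By the projection formula for $\rho$, the line ${\mc D}_W$ is the product over $j$ of the lines \eqref{eq:reldet} for $(L_j,s=-q_j)$, divided by those for $(L_j,s=1-q_j)$. Here we use the frame $d\zeta^{q_j}$. It is defined up to a constant, which acts trivially on \eqref{eq:reldet}.

Let ${\mc D}_T$ be the line \eqref{eq:reldet} for ${\mc F}=T(-w)$ and $s=1$, with the frame $\zeta\partial_\zeta$. Through $H_-$, a coordinate determines generators $\tau_W$ of ${\mc D}_W$ and $\tau_T$ of ${\mc D}_T$. Put
\[
{\mc D}={\mc D}_T\otimes{\mc D}_W,\qquad \tau=\tau_T\tau_W .
\]

Let $\delta_k$ be the action of the vector field $\zeta^{k+1}\partial_\zeta$ by Lie derivative. In our frames it is the operator of Lemma \ref{lem:det}, with $c=(k+1)q_j$ for $L_j$ and $c=-k$ for $T(-w)$. Adding the contributions gives
\begin{equation}\label{eq:anomaly}
\delta_1\tau=(\hat c-2)\,\eps\,\tau,\qquad \delta_2\tau=\tfrac12(\hat c-1)\,\eps^2\,\tau .
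\end{equation}

\subsection{An invariant element}

Write a formal section of $T\otimes{\mc N}$ at $w$ as
\[
\xi=e^{\eps/\zeta}(g_0+g_1\zeta+g_2\zeta^2+\cdots)\,\partial_\zeta .
\]
Let ${\mc P}$ be the bundle of principal parts of order at most four of $\omega\otimes\omega_{\log}\otimes{\mc N}^{-1}$ at $w$. Under the residue pairing, it has the basis $g_0,\dots,g_3$.

The relative dualizing sheaf $\omega_{B/S^+}$ has the basis $1,z,z^2,z^3$, where $z^k$ is the functional $f\mapsto\partial_\eps^kf(0)$. Multiplication by $\eps$ acts on it as $\partial_z$. Define
\begin{equation}\label{eq:X}
y=g_0z-ag_1,\qquad X=y^3-(g_1^2-4g_0g_2)\,y-g_0^2g_3 .
\end{equation}

\begin{prop}\label{prop:inv}
The element $X\tau^{-1}$ does not depend on $\zeta$. It defines a global section ${\mc X}$ of $\Sym^3{\mc P}\otimes{\mc D}^{-1}\otimes\omega_{B/S^+}$.
\end{prop}

\begin{proof}
Under rescaling of $\zeta$, the variable $g_n$ has weight $n-1$, the variable $z$ has weight one, and $\tau$ is fixed. So $X\tau^{-1}$ is fixed. The remaining coordinate changes form a prounipotent group whose Lie algebra is generated by $\delta_1$ and $\delta_2$.

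The Lie derivative of $\xi$ gives the contragredient action
\[
\delta_kg_n=(2k+1-n)\,g_{n-k}+\eps\,g_{n-k+1},
\]
where $g_n=0$ for $n<0$. Combine this with \eqref{eq:anomaly} and replace $\eps$ by $\partial_z$. On the coefficient of $\tau^{-1}$, which is cubic in the $g_n$, the two generators act as
\begin{align*}
\delta_1&=2g_0\partial_{g_1}+g_1\partial_{g_2}+2a\,\partial_z,\\
\delta_2&=3g_0\partial_{g_2}+2g_1\partial_{g_3}+(g_0\partial_{g_1}+g_1\partial_{g_2}+g_2\partial_{g_3})\,\partial_z+(a-2)\,\partial_z^2 .
\end{align*}
The derivation $\delta_1$ kills each of $y$, $g_0$, $g_3$ and $g_1^2-4g_0g_2$. For the second operator we find
\[
\delta_2(y^3)=-12g_0^2y,\qquad \delta_2\big((g_1^2-4g_0g_2)y\big)=-12g_0^2y-2g_0^2g_1,\qquad \delta_2(g_0^2g_3)=2g_0^2g_1 .
\]
Hence $\delta_1X=\delta_2X=0$.
\end{proof}

\subsection{The bubble}

We now restrict $B$ to $D_i$, or to the double cover of $\Sigma$ on which the branches are ordered. Choose the coordinate $\zeta$ on the bubble $R$ so that $w=0$ and the other two special points are $-1$ and $\infty$. Over $D_i$ we put $x_i$ at $-1$. Over $\Sigma$ we attach $x_+$ to $-1$ and $x_-$ to $\infty$. The bundles ${\mc N}^s$ are trivial on the rest of the curve. So restricting quadratic differentials maps ${\mc E}$ to the ordinary cotangent bundle of $D_i$ or $\Sigma$.

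\begin{lemma}\label{lem:bubble}
With these conventions the following hold.
\begin{enumerate}
\item The generator of ${\mc D}_T$ defined by the acyclicity of $T(-w)|_R$ is $e^\eps\tau_T$.
\item Over $D_i$, the class $c^\eps(\phi)\prod_l\Psi_l^{k_l}$ restricts to
\[
e^{-(k_i+p(\phi_i))\eps}\,\tau_W\,c(\phi)\prod_l\psi_l^{k_l}.
\]
\item Write $\Delta_\gamma=\sum\phi_+\otimes\phi_-$ with homogeneous terms. Over a component of $\Sigma$ of type $\gamma$, the same class restricts to
\[
\sum e^{-p(\phi_-)\eps}\,\tau_W\,\tilde c(\phi\otimes\phi_+\otimes\phi_-)\prod_l\psi_l^{k_l},
\]
where $\tilde c$ is the virtual class of the normalized curve.
\end{enumerate}
\end{lemma}

\begin{proof}
The generator defined by an acyclic sheaf on $R$ is $\tau(H')$, where $H'$ is its space of sections on $R\smallsetminus\{w\}$. For $T(-w)|_R$ we have $H'=(1+\zeta)H_-$ in the frame $\zeta\partial_\zeta$. So Item (1) follows from Lemma \ref{lem:det}.

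For Item (2), take the function $e^{s\eps/\zeta}$ on $R$ and extend it by $1$ to the rest of the curve. This trivializes ${\mc N}^s$ globally, compatibly in $s$. It identifies the deformed Hodge datum with the undeformed one, whose class is $c$ by Proposition \ref{prop:zero}. The value of the function at $x_i$ is $e^{-s\eps}$. So the identification multiplies $u_j(x_i)$ by $e^{q_j\eps}$ and $\Psi_i$ by $e^{-\eps}$. The insertion at $x_i$ acquires the factor $e^{(|\phi_i|-k_i)\eps}$, and the other insertions are unchanged.

It remains to compare the resulting generator of ${\mc D}_W$ with $\tau_W$. Consider sections of $L_j$ with vanishing order $\theta$ at $x_i$. For ${\mc L}_0$ we have $\theta=\theta_j$. For ${\mc L}_1$ we have $\theta=\theta_j'$, where $\theta_j'=\theta_j$ if $\theta_j\neq0$ and $\theta_j'=1$ otherwise. The sheaf on $R$ with orders $\theta$ at $-1$ and $1-\theta$ at $\infty$ is acyclic. It is a subsheaf or a quotient of the sheaf on the whole curve, and our identification is the identity on the remaining part. So the resulting generator is the one defined by this acyclic sheaf.

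In the frame $d\zeta^{q_j}$, this sheaf has $H'=(1+\zeta)^{\theta-q_j}H_-$. By Lemma \ref{lem:det}, the generator is $e^{b\eps}\tau_W$ with
\[
b=\sum_j\big(-q_j(\theta_j-q_j)-(1-q_j)(\theta_j'-q_j)\big)
=-\sum_{\theta_j\ne0}(\theta_j-q_j)-\sum_{\theta_j=0}(1-2q_j).
\]
By \eqref{eq:p} we have $b+|\phi_i|=-p(\phi_i)$. This proves Item (2).

For Item (3), trivialize ${\mc N}^s$ at the node of $C$ by means of the point $-1$ of the bubble, and apply Proposition \ref{prop:split}. On $C^+$ this normalizes the node at $-1$, which does not affect the relative determinants at $w$. The bubble becomes a tail carrying the insertion $\phi_-$ at $-1$. Item (2) applies to it.
\end{proof}

\section{The Residue Formula}\label{sec:res}

We place the classes constructed so far in one complex on $B$, whose cohomology sheaves are supported over $D\cup\Sigma$. Computing an integral in two ways then gives Theorem \ref{thm:L2}.

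\subsection{The Koszul complex}

Let ${\mc G}$ be the subsheaf of $\pi^+_*(\omega\otimes\omega_{\log}(w)\otimes{\mc N}^{-1})$ defined by the vanishing of the residues at all nodes of $C^+$. Here $\omega_{\log}$ still denotes $\omega(D)$. Then ${\mc G}$ is a vector bundle which equals $\Omega_{S^+}$ at $\eps=0$. By Serre duality,
\[
\det{\mc G}=\omega_{S^+}\otimes{\mc D}_T .
\]
Let $\ell\subset{\mc P}$ be the line spanned by $g_0$. Taking the principal part at $w$ gives a map $\varrho:{\mc G}\to\ell$. For $j\in{\mb Z}$ put
\[
{\mc K}_j=\bigoplus_{p=0}^{m+1}\Lambda^p{\mc G}[p]\otimes\ell^{\,j-p},
\]
with differential the contraction with $\varrho$. The sum of the ${\mc K}_j$ is a differential graded algebra. It receives two kinds of classes.

First, pullback along $\rho$ gives a map ${\mc E}\to{\mc G}$ whose image is killed by $\varrho$. Hence $\Lambda^j{\mc E}[j]$ maps to ${\mc K}_j$.

Second, define ${\mc G}_4$ like ${\mc G}$, but with poles of order four at $w$. The inclusion $[{\mc G}\to\ell]\to[{\mc G}_4\to{\mc P}]$ is a quasi-isomorphism. This gives morphisms ${\mc P}\to{\mc K}_1$ and $\Sym^3{\mc P}\to{\mc K}_3$ in the derived category.

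Let ${\sf b}$ be the component of $c^\eps(\phi)\prod_i\Psi_i^{k_i}$ in $H^{m-2}(B,\Lambda^{m-2}{\mc E}\otimes{\mc D}_W)$. Multiplying it by the section of Proposition \ref{prop:inv}, we obtain a class
\begin{equation}\label{eq:total}
{\mc X}{\sf b}\in{\mb H}^0\big(B,{\mc K}_{m+1}\otimes{\mc D}_T^{-1}\otimes\omega_{B/S^+}\big).
\end{equation}
The term with $p=m+1$ is a quotient of this complex, and it equals $\omega_B[m+1]$. Projecting to it and applying the Serre trace defines an integral $\int_B$ on the group in \eqref{eq:total}.

\subsection{Localization}

Let $\Gamma$ be a component of $D\cup\Sigma$, of codimension $r\in\{1,2\}$ in $S^+$. Write $B_\Gamma$ for the restriction of $B$. Restricting quadratic differentials to the curve with the bubble removed gives an exact sequence
\begin{equation}\label{eq:conormal}
0\to N_\Gamma^\vee\to{\mc G}|_{B_\Gamma}\to\Omega_\Gamma\to0 .
\end{equation}
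A section of ${\mc G}|_{B_\Gamma}$ vanishes on the bubble, because there it is a quadratic differential with only three simple poles. So $\varrho$ vanishes on $B_\Gamma$.

With the coordinate of Lemma \ref{lem:bubble}, write $\sigma$ for the generator $g_0$ of $\ell$. We obtain a multiplicative restriction map
\begin{equation}\label{eq:restr}
{\mc K}_j\to\bigoplus_p\Omega^p_\Gamma[p]\otimes{\mc O}_{B_\Gamma}\,\sigma^{j-p}.
\end{equation}
The sequence \eqref{eq:conormal} also identifies $\det{\mc G}$ with $\omega_{S^+}$ over $\Gamma$. This identification discards the acyclic sheaf of quadratic differentials on $R$ with three simple poles, which is Serre dual to $T(-w)|_R$. By Lemma \ref{lem:bubble}(1), it is given by the generator $e^\eps\tau_T$. We use this generator to trivialize ${\mc D}_T$ over $\Gamma$.

\begin{prop}\label{prop:loc}
For every class ${\sf z}$ in the group in \eqref{eq:total},
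\[
\int_B{\sf z}=\sum_\Gamma m_\Gamma\int_{B_\Gamma}\frac{{\sf z}|_\Gamma}{e_\Gamma},
\qquad
e_\Gamma=\begin{cases}-\sigma-\psi_i,&\Gamma\subset D_i,\\ (e^{-\eps}\sigma-\psi_+)(-\sigma-\psi_-),&\Gamma\subset\Sigma.\end{cases}
\]
Here $m_\Gamma$ is the multiplicity of $\Gamma$ in the preimage of the corresponding stratum of $\ov{\mc M}_{g,n+1}$. The inverse of $e_\Gamma$ is expanded in powers of $\psi/\sigma$. An integral over $\Sigma$ means half the integral over its ordered double cover.
\end{prop}

\begin{proof}
At $\eps=0$, the map $\varrho$ is the restriction of one-forms to the fibers of $S^+\to S$, with values in $\omega_{\log}$. It is surjective away from $D\cup\Sigma$. In normal coordinates it is contraction with $x\partial_x$ near $D$, and with $x_1\partial_{x_1}-x_2\partial_{x_2}$ near $\Sigma$. So the sum over $\Gamma$ of the maps \eqref{eq:restr} is a quasi-isomorphism modulo $\eps$. Both sides are locally flat over ${\mb C}[\eps]/(\eps^4)$, hence it is a quasi-isomorphism. We may therefore work with supports in one component $\Gamma$, in an analytic neighborhood of it. In the case of $\Sigma$ we pass to the double cover of this neighborhood.

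Let ${\sf n}$ be a node of the bubble, and let $\{x=0\}$ be the divisor on which it persists. Dropping the residue condition at ${\sf n}$ enlarges ${\mc G}$ by ${\mc O}_{\{x=0\}}$, and $\varrho$ extends to the larger sheaf. The resulting extension class $\Theta_{\sf n}\in{\mb H}^0({\mc K}_1)$ has two properties.

First, multiplying a section of residue one by $x$ gives the conormal vector of the divisor. Thus $\Theta_{\sf n}$ is the Gysin image of that vector. At $\eps=0$ its component in $H^1(\Omega)$ is the class of the divisor. It is counted with its multiplicity over $\ov{\mc M}_{g,n+1}$, since our residues are taken in coarse coordinates. Put $\Theta=\prod_{\sf n}\Theta_{\sf n}$. The projection formula gives
\begin{equation}\label{eq:gysin}
\int_B{\sf z}'\,\Theta=m_\Gamma\int_{B_\Gamma}{\sf z}'|_\Gamma
\end{equation}
for every class ${\sf z}'$ supported on $\Gamma$, with ${\mc K}_{m+1-r}$ in place of ${\mc K}_{m+1}$. The determinants here are identified by \eqref{eq:conormal}.

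Second, on the nodal curve the larger sheaf allows double poles with equal coefficients on the two branches of ${\sf n}$. So $\Theta_{\sf n}$ restricts to the sum of the classes $\xi'$ of the two branches. On the branch outside the bubble, this class is $-\psi$.

On the bubble, principal parts map to $H^1(R,\omega_{\log}^2\otimes{\mc N}^{-1})=\ell$. This space is dual to the line of global logarithmic vector fields
\begin{equation}\label{eq:field}
\xi=\sigma\,e^{\eps/\zeta}(1+\zeta)\,\partial_\zeta .
\end{equation}
The derivative of this field is $e^{-\eps}\sigma$ at $-1$ and $-\sigma$ at $\infty$. Hence $\Theta|_\Gamma=e_\Gamma$.

This class is invertible. Since \eqref{eq:restr} is a multiplicative quasi-isomorphism near $\Gamma$, the part of ${\sf z}$ supported on $\Gamma$ equals ${\sf z}'\Theta$, where ${\sf z}'|_\Gamma={\sf z}|_\Gamma/e_\Gamma$. Now use \eqref{eq:gysin}.
\end{proof}

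\subsection{Proof of Theorem \ref{thm:L2}}

We apply Proposition \ref{prop:loc} to ${\sf z}={\mc X}{\sf b}$, and multiply both sides by the normalizing constant in the definition of $\Omega_{g,n}$.

\subsubsection{The left side}

Only the projection of ${\mc K}_3$ to $\Lambda^3{\mc G}[3]$ contributes to the integral. The map ${\mc P}\to{\mc G}[1]$ kills $g_0$. By \eqref{eq:X},
\[
X\equiv-P(a)\,g_1^3\pmod{g_0}.
\]
This expression does not involve $z$, so it evaluates everything at $\eps=0$. There $g_1$ maps to $\xi'(w)=-\psi_{n+1}$. By Proposition \ref{prop:zero} and the unit axiom, the left side is
\begin{equation}\label{eq:lhs}
P(a)\,\langle\tau_3({\bf 1})\Pi\rangle_g .
\end{equation}
We have used that $\psi_{n+1}$ kills the difference between $\psi_i$ and its pullback from $\ov{\mc M}_{g,n}$.

\subsubsection{The markings}

By \eqref{eq:field}, the restrictions of $g_0,g_1,g_2,g_3$ to any $\Gamma$ are $\sigma,\sigma,0,0$. Hence $X|_\Gamma=\sigma^3P(z-a)$. The functional $P(z-a)$ sends $e^{b\eps}$ to $P(b-a)$.

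In our trivialization, $\tau_T^{-1}$ contributes the factor $e^\eps$. By Lemma \ref{lem:bubble}(2), the total exponent over $D_i$ is $b=1-k_i-p(\phi_i)$. Therefore
\[
P(b-a)=-P(k_i+\mu_i+\tfrac32).
\]
The term of $\sigma^3/(-\sigma-\psi_i)$ that is independent of $\sigma$ is $-\psi_i^2$. So $D_i$ contributes
\begin{equation}\label{eq:mark}
P(k_i+\mu_i+\tfrac32)\,\langle\Pi^{(i)}\rangle_g .
\end{equation}

\subsubsection{The nodes}

Over $\Sigma$, the term of $\sigma^3/e_\Gamma$ that is independent of $\sigma$ is $e^\eps\psi_--e^{2\eps}\psi_+$. Include the factor $e^\eps$ from $\tau_T^{-1}$ and use Lemma \ref{lem:bubble}(3). The insertion $\phi_+\otimes\phi_-$ then occurs with the factor
\[
P\big(2-p(\phi_-)-a\big)\,\psi_--P\big(3-p(\phi_-)-a\big)\,\psi_+ .
\]
Write $\mu_\pm=\mu(\phi_\pm)$, so that $\mu_+=-\mu_-$. Since $P$ is odd, this factor equals
\[
-P(\mu_-+\tfrac12)\,\psi_--P(\mu_++\tfrac12)\,\psi_+ .
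\]
Sum over the components of $\Sigma$ with the multiplicities $m_\Gamma$. By Fact \ref{fact} this replaces $\Delta_\gamma$ by $\eta^{-1}$, because averaging and scaling commute with $\mu$. The two terms are exchanged by reordering the branches, which cancels the factor $1/2$. So $\Sigma$ contributes
\begin{equation}\label{eq:node}
-\sum_{b,c}\eta^{bc}P(\mu_c+\tfrac12)\,\langle\tau_0(\phi_b),\tau_1(\phi_c)\,|\,\Pi\rangle_g .
\end{equation}

By Proposition \ref{prop:loc}, the quantity \eqref{eq:lhs} is the sum of the terms \eqref{eq:mark} and \eqref{eq:node}. This is \eqref{eq:L2}, so Theorems \ref{thm:L2} and \ref{thm:main} are proved. \qed

\begin{rem}
The constants can be checked on the theory of a point, where $a=5/2$. For $g=1$ and $\Pi=\tau_0^2$, the three kinds of terms in \eqref{eq:L2} give the identity
\[
\frac{105}{8}\cdot\frac1{24}=2\cdot\frac{15}{8}\cdot\frac1{24}+\frac38\Big(1+\frac1{24}\Big).
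\]
\end{rem}

\end{document}
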